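\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{prob}{Open problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vspan}{\operatorname{span}}

\begin{document}

\title[Ranks and steps of non-smooth and branching geodesics]{The exact ranks and steps of non-smooth and branching sub-Riemannian geodesics}
\author{Claude}
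\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the ranks $r$ and steps $s$ for which sub-Riemannian minimizing geodesics can be non-smooth or can branch. In Carnot groups, each phenomenon occurs exactly when $s\ge5$, or $s=4$ and $r\ge3$. In real-analytic manifolds, each occurs exactly when $s\ge4$, or $s=3$ and $r\ge3$, and the examples can be taken left-invariant. In the four minimal cases we also find the optimal pointwise regularity at interior times: it is $C^{1,1/2}$ in three of them and $C^{1,1}$ in the fourth.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(M,\Delta,g)$ be a sub-Riemannian manifold, that is, a connected manifold with a bracket-generating subbundle $\Delta\subset TM$ and a metric $g$ on $\Delta$. The \emph{rank} $r$ is the dimension of the fibers of $\Delta$. The \emph{step} $s$ is the least integer such that brackets of at most $s$ sections of $\Delta$ span the tangent space at every point. We call $(r,s)$ the \emph{type} of $M$. A \emph{minimizing geodesic}, or simply a \emph{geodesic}, is a horizontal curve, parametrized by arc-length, that is shortest among horizontal curves with the same endpoints. A \emph{Carnot group} of type $(r,s)$ is a simply connected Lie group with stratified Lie algebra $V_1\oplus\dots\oplus V_s$, $\dim V_1=r$, endowed with the left-invariant structure given by a scalar product on $V_1$. The free one is denoted by $\F_{r,s}$. See \cite{ABB} for background.

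Normal geodesics solve a Hamiltonian equation, so in a real-analytic structure they are analytic. Strictly abnormal geodesics can lose regularity and can branch. This paper finds the types in which they do.

\subsection{The regularity problem}
Geodesics are smooth in step two and in type $(2,3)$, see \cite{AS,LS}. They are also smooth in Carnot groups of step three \cite{TY,LLMV} and in Carnot groups of type $(2,4)$ \cite{LM}. They have no corners \cite{HL}, and they are $C^1$ in all manifolds of type $(2,4)$ \cite{BCJPS}.

The first non-smooth geodesic, found in \cite{notall}, is singular at an endpoint. Rossi, Schiavoni Piazza and Socionovo \cite{RSS} then obtained geodesics of class $C^2\setminus C^3$ with an interior singularity, and lifted them to a Carnot group of step nine. Cavallucci, Le Donne and Nicolussi Golo \cite{CLN} constructed a geodesic of exact class $C^{1,1/2}$ in a Carnot group of type $(2,5)$. All these examples have step at least five. Further examples appear in \cite{BPS}, and arbitrarily small H\"older exponents are reached in large step in \cite{small}. Le Donne and Lokutsievskiy \cite{LL} report an example of Wang and Zelenko with discontinuous velocity. They also prove that geodesics are $C^{1,1/8}$ up to step five, and $C^{1,1/4}$ when their degree of abnormality is two, which covers step three.

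These works do not decide smoothness in Carnot groups of step four and rank at least three, in manifolds of step three and rank at least three, or in manifolds of type $(2,4)$.

\subsection{The branching problem}
Two geodesics defined on the same interval \emph{branch} at an interior time $t_0$ if they agree up to $t_0$ and do not agree on any interval $[t_0,t_0+\delta]$. Analytic curves cannot do so. For smooth structures, branching was found by Mietton and Rizzi \cite{MR} among normal geodesics, and by Rizzi, Sigalotti and Tedesco \cite{RST} among regular abnormal ones. The first examples in real-analytic manifolds and in Carnot groups are those of \cite{RSS}.

\subsection{The main results}
The main theorems of \cite{RSS} assert that non-smooth branching geodesics exist in some real-analytic manifold and in some Carnot group. We replace each assertion by a dichotomy covering all types.

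\begin{theorem}\label{thm:carnot}
Let $r,s\ge2$.
\begin{enumerate}[(i)]
\item If $s\le3$ or $(r,s)=(2,4)$, then in every Carnot group of type $(r,s)$ geodesics are analytic and do not branch.
\item In all other cases, $\F_{r,s}$ contains a one-parameter family of geodesics $\g_a:[-\e,\e]\to\F_{r,s}$, any two of which branch at $0$. Each $\g_a$ is of class $C^{1,1/2}$, and is not $C^{1,\alpha}$ near $0$ for any $\alpha>1/2$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:manifold}
Let $r,s\ge2$.
\begin{enumerate}[(i)]
\item If $s=2$ or $(r,s)=(2,3)$, then in every real-analytic sub-Riemannian manifold of type $(r,s)$ geodesics are analytic and do not branch.
\item In all other cases, there is a left-invariant structure of type $(r,s)$ on a nilpotent Lie group with a geodesic that branches at an interior time and is not twice differentiable there.
\end{enumerate}
\end{theorem}

The parts (i) are essentially known, and we include short proofs. The non-smoothness in Theorem \ref{thm:carnot}(ii) for $s\ge5$ is due to \cite{CLN}. The new cases are Carnot groups of step four, starting from the least possible rank, and manifolds of types $(r,3)$, $r\ge3$, and $(2,4)$. In types $(3,3)$ and $(2,4)$ our groups have growth vectors $(3,6,10)$ and $(2,3,5,8)$. By Theorem \ref{thm:carnot}(i), their tangent cones have only analytic geodesics.

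The example in $\F_{3,4}$ is explicit. For small $\rho>0$ and $\sqrt\rho\le a\le\sqrt{2\rho}$, it is a short arc of the horizontal lift of
\[
x\mapsto\begin{cases}\big(x,\ 0,\ x^2/(1-\rho x)\big),&x\le0,\\ \big(x,\ ax^{3/2},\ x^2\big),&x\ge0.\end{cases}
\]
The construction starts from the functional $\int(xy-\frac52w)^2dx$, where $dw=y\,dx$. This functional was introduced in \cite{CLN} and has degree five. We lower its degree to four by trading $x^2$ for a third horizontal coordinate $z$, which is kept near $x^2$. The trade creates a first-order error proportional to $y^2$. On the right branch we have $y^2=a^2xz$, so another term of degree four cancels this error. On the left, the same term bends the parabola into a hyperbola.

Our last result shows that, in the four minimal cases, no interior singularity is worse than the ones we construct.

\begin{theorem}\label{thm:sharp}
Let $\g$ be a geodesic of $M$ and let $t_0$ be an interior time. In local coordinates,
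\[
\g(t)=\g(t_0)+(t-t_0)\dot\g(t_0)+O(|t-t_0|^{q})\qquad\text{as }t\to t_0,
\]
where
\begin{enumerate}[(i)]
\item $q=3/2$ if $M$ is a Carnot group of type $(3,4)$ or $(2,5)$, or a smooth manifold of type $(3,3)$;
\item $q=2$ if $M$ is a smooth manifold of type $(2,4)$.
\end{enumerate}
In each of the three cases in (i), $O$ cannot be replaced by $o$. In case (ii), $\g$ need not have a second-order Taylor expansion at $t_0$.
\end{theorem}

\subsection{Further directions}
Theorem \ref{thm:sharp} is pointwise: the implied constant depends on $\g$ and on $t_0$. We do not prove a uniform H\"older bound with these exponents, and our argument does not cover higher rank.

\begin{prob}
Does the expansion with $q=3/2$ hold in all manifolds of step three and in all Carnot groups of step four?
\end{prob}

\subsection{Structure of the paper}
Section \ref{sec:prelim} recalls the tools we quote and introduces three polynomial models. Section \ref{sec:analytic} proves the parts (i) of Theorems \ref{thm:carnot} and \ref{thm:manifold}. In Section \ref{sec:length} we bound the length that a competitor can gain in the models. In Section \ref{sec:proof} we show that the endpoint constraint rules out any gain, which gives the parts (ii). Section \ref{sec:cut} contains a shortening argument for general geodesics, and Section \ref{sec:sharp} uses it to prove Theorem \ref{thm:sharp}.

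\section{Preliminaries and reduction to three models}\label{sec:prelim}

\subsection{Extremals}
Let $\g$ be a geodesic on a compact interval containing $0$, and set $o=\g(0)$. Let $X_1,\dots,X_r$ be an orthonormal frame near $\g$, and write $X_\nu=\sum_i\nu_iX_i$ for $\nu\in\R^r$. The \emph{control} $u$ is defined by $\dot\g=X_u(\g)$, and we put $\bx(t)=\int_0^tu$. Let $P_t$ be the flow of $X_{u(\cdot)}$ from time $0$ to time $t$. For a vector field $E$ and $\la\in T_o^*M$, set
\[
E^t=P_t^*E,\qquad h_E(t)=\la(E^t(o)).
\]
Then
\begin{equation}\label{eq:adjoint}
\tfrac d{dt}E^t=[X_{u(t)},E]^t,\qquad \dot h_E=h_{[X_u,E]}.
\end{equation}
Let $U_k\subset T_oM$ be the span of the vectors $E^t(o)$, where $t$ is arbitrary and $E$ is a bracket of the frame of length at most $k$. The elements of $\Lambda:=U_2^\perp$ are the \emph{Goh covectors}. In a Carnot group we use a left-invariant frame and take $o$ to be the identity. Then $E^t(o)=\operatorname{Ad}_{\g(t)}E$, and $\bx$ is the projection of $\g$ to $V_1$.

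We quote three results.
\begin{enumerate}[(F1)]
\item (Goh and generalized Legendre conditions; \cite{AS}, \cite[Ch.\ 12]{ABB}.) If $\g$ is not normal, there is a nonzero $\la\in\Lambda$ such that $h_{[X_\nu,[X_{u(t)},X_\nu]]}(t)\ge0$ for a.e.\ $t$ and all $\nu$.
\item (\cite{HL}.) If a geodesic has both one-sided derivatives at a time, they are equal.
\item (\cite{NSW}.) If $E$ is a bracket of length $k$, then $d(p,e^{\sigma E}p)\le C|\sigma|^{1/k}$ for small $\sigma$, locally uniformly in $p$.
\end{enumerate}

We also use the standard lifting argument, cf.\ \cite{RSS,CLN}.

\begin{lemma}\label{lem:lift}
Let $X_1,\dots,X_k$ be a complete orthonormal frame of $M$ generating a finite-dimensional Lie algebra $\mathfrak n$. Let $G$ be a simply connected Lie group with a bracket-generating left-invariant orthonormal frame $\tilde X_1,\dots,\tilde X_r$, $r\ge k$. Assume that a homomorphism $\operatorname{Lie}(G)\to\mathfrak n$ sends $\tilde X_i$ to $X_i$ for $i\le k$, and to $0$ for $i>k$. If $u$ is the control of a geodesic of $M$, then $(u,0)$ is the control of a geodesic of $G$.
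\end{lemma}

\begin{proof}
By Palais's theorem \cite{Pal}, the homomorphism integrates to a right action of $G$ on $M$. The orbit map of the initial point sends a curve with control $(u',u'')$ to the curve with control $u'$. Hence a shorter competitor in $G$ would project to a shorter competitor in $M$.
\end{proof}

\subsection{The models}
Let $0<|a|\le\frac12$, $\kappa\in[1,2]$ and $\rho=a^2/\kappa$. Write $x_+=\max\{x,0\}$.

The model $\M_1$ is $\R^5$, with coordinates $(x,y,z,w,v)$ and orthonormal frame
\begin{gather*}
X=\partial_x+y\partial_w+A\partial_v,\qquad Y=\partial_y,\qquad Z=\partial_z+B\partial_v,\\
A=9\kappa(z^2-2x^2z)-9a^2xz^2-10y^2z,\qquad B=7xy^2-35wy.
\end{gather*}
The models $\M_2$ and $\M_3$ are $\R^4$, with coordinates $(x,y,w,v)$ and orthonormal frame $X=\partial_x+y\partial_w+A\partial_v$, $Y=\partial_y$, where
\[
A=4x^2y^2+35w^2\ \text{ in }\M_2,\qquad A=x^2y^2+12w^2+\tfrac13y^3-a^2x^4y\ \text{ in }\M_3.
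\]
Up to a change of coordinates, $\M_2$ is the structure of \cite{CLN}. In $\M_2$ and $\M_3$ we put $z=0$, so that the three models can be treated together. Define
\[
\begin{array}{llll}
\M_1:& f=ax_+^{3/2},& g=x^2/(1-\rho x)\text{ for }x\le0,\quad g=x^2\text{ for }x\ge0,& q=3/2;\\[2pt]
\M_2:& f=ax_+^{3/2},& g=0,& q=3/2;\\[2pt]
\M_3:& f=ax|x|\ \text{ or }\ f=-ax^2,& g=0,& q=2.
\end{array}
\]
Let $\g^\e$ be the horizontal curve through the origin whose $(x,y,z)$-projection is
\[
c(x)=(x,f(x),g(x)),\qquad |x|\le\e.
\]

\begin{theorem}\label{thm:models}
There are absolute constants $a_0,\e>0$ such that, in each model and for $0<|a|\le a_0$, the curve $\g^\e$ is the unique length-minimizer between its endpoints, up to reparametrization.
\end{theorem}

The frames are triangular, hence complete. Let $\mathfrak n_i$ be the Lie algebra generated by the frame of $\M_i$.

\begin{lemma}\label{lem:algebras}
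The three algebras are nilpotent, and $\mathfrak n_1$, $\mathfrak n_2$ have class at most $4$ and $5$, respectively. The left-invariant structures defined by the frames on the simply connected groups $G_1$, $G_3$ of $\mathfrak n_1$, $\mathfrak n_3$ have growth vectors $(3,6,10)$ and $(2,3,5,8)$.
\end{lemma}

\begin{proof}
Give $x,y,z$ weight $1$ and $w$ weight $2$. Give $v$ weight $4$, $5$, $6$ in $\M_1$, $\M_2$, $\M_3$, respectively. Every frame field lowers the weighted degree, which proves the first assertion.

In $\M_1$ we have
\[
[Y,X]=\partial_w-20yz\,\partial_v,\quad [Y,Z]=(14xy-35w)\partial_v,\quad [Z,X]=18\big(\kappa(z-x^2)-a^2xz+y^2\big)\partial_v.
\]
Every bracket of length at least three is $\partial_v$ times an affine function of $(x,y,z)$. The brackets $[Y,[Y,X]]$, $[Y,[Y,Z]]$, $[Y,[Z,X]]$, $[Z,[Z,X]]$ give the functions $-20z$, $14x$, $36y$, $18(\kappa-a^2x)$, which span all affine functions. This gives $(3,6,10)$.

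In $\M_3$, the brackets of length three are $\partial_v$ times $2x^2+2y$ and $4xy-4a^2x^3-24w$. Those of length four are $\partial_v$ times $2$, $4x$ and $-20y-12a^2x^2$. Since $3a^2\neq5$, the last three functions and $x^2+y$ span $\vspan\{1,x,x^2,y\}$. This space is invariant under $X$ and $Y$, so the growth vector is $(2,3,5,8)$.
\end{proof}

\section{Analyticity in low rank and step}\label{sec:analytic}

\begin{lemma}\label{lem:line}
Let $r=2$. Assume that $u_1h_{E_1}+u_2h_{E_2}=0$ a.e., for some covector and some brackets $E_1,E_2$ with $(h_{E_1},h_{E_2})(t_0)\neq0$. Then $\g$ is smooth near $t_0$, and analytic if the structure is.
\end{lemma}

\begin{proof}
The curve $\la(t)=(P_t^{-1})^*\la$ in $T^*M$ solves $\dot\la=u_1\vec H_1+u_2\vec H_2$, where $\vec H_i$ is the Hamiltonian lift of $X_i$. By assumption, near $t_0$ we have $u=\pm n(\la(t))$ for a smooth (or analytic) map $n$ into the unit circle. Hence $\la(t)=\Gamma(\sigma(t))$, where $\Gamma$ is an integral curve of $n_1\vec H_1+n_2\vec H_2$ and $|\dot\sigma|=1$ a.e. Since $\g$ is injective, $\sigma$ is monotone, and thus affine.
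\end{proof}

\begin{lemma}\label{lem:conic}
Let $\g$ be a geodesic in a Carnot group of rank two. If a nonzero polynomial of degree at most two vanishes along $\bx$, then $\g$ is analytic.
\end{lemma}

\begin{proof}
While $\bx$ stays on a regular analytic curve, $\g$ stays on a horizontal lift of that curve, and by injectivity it runs along it monotonically. This settles every conic except a pair of crossing lines. In that case, monotonicity shows that $\bx$ meets the vertex at most once, and by (F2) it does not turn there.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:carnot}(i) and \ref{thm:manifold}(i)]
It is enough to prove analyticity, which is a local property. In step two we have $\Lambda=0$, so $\g$ is normal by (F1). In type $(2,3)$, let $\g$ be not normal, take $0\ne\la\in\Lambda$, and put $E=[X_1,X_2]$. Differentiating $h_E=0$ gives $u_1h_{[X_1,E]}+u_2h_{[X_2,E]}=0$. The two coefficients never vanish together because the step is three, so Lemma \ref{lem:line} applies.

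In a Carnot group of step three we argue as in \cite{TY,LLMV}. The curve is a geodesic of the Carnot subgroup generated by the span of $\bx$, so we may assume that $\bx$ spans $V_1$. If $\la\in\Lambda$, then $\la$ vanishes on $V_1\oplus V_2$, and $\la([\bx(t),E])=0$ for all $E\in V_2$ and all $t$. Hence $\la=0$, and $\g$ is normal.

In a Carnot group of type $(2,4)$, take $0\neq\la\in\Lambda$ and $E=[X_1,X_2]$. Then
\[
0=h_E=\la([\bx,E])+\tfrac12\la([\bx,[\bx,E]]).
\]
The bracket $[X_i,[X_j,E]]$ is symmetric in $i,j$, so the right-hand side is a nonzero polynomial in $\bx$. Lemma \ref{lem:conic} concludes the proof.
\end{proof}

\section{Length estimates for competitors}\label{sec:length}

In this section and the next we work in one of the models. The letter $C$ denotes absolute constants, and $\e$ is smaller than an absolute constant. We have $f'(0)=g'(0)=0$ and
\begin{equation}\label{eq:fg}
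|f''|\le2|a||x|^{q-2},\qquad |g''|\le2\qquad\text{for }0<|x|\le1.
\end{equation}

\begin{definition}
A \emph{competitor} is a horizontal curve on $[0,T]$, parametrized by arc-length, which has the same endpoints as $\g^\e$, is not longer than $\g^\e$, and is not a reparametrization of $\g^\e$.
\end{definition}

Fix a competitor, and let $\omega=(x,y,z)$ be its projection. Then $T\le3\e$ and $|x|\le4\e$. The functions
\[
\eta=y-f(x),\qquad \xi=z-g(x),\qquad W=w-\int_0^xf
\]
vanish at $0$ and $T$, and $dW=\eta\,dx$. Integrals are taken along the competitor, and norms refer to $dt$. With $\tau=c'/|c'|$, set
\[
D=\frac12\int|\dot\omega-\tau(x)|^2dt,\qquad U=(x^2\eta^2+W^2+\xi^2)^{1/2},\qquad I=\int U^2dt.
\]
We have $0<D\le2T\le6\e$, since $D=0$ would force $\omega$ to follow $c$. The use of the defect $D$ and of the peak estimate in Lemma \ref{lem:interp} goes back to Liu and Sussmann \cite{LS}; see also \cite{BPS}.

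\begin{lemma}\label{lem:defect}
We have $\|\dot\eta\|_2^2\le CD$ and
\begin{equation}\label{eq:calib}
D\le\Big|\int\tau_2(x)\,d\eta\Big|+\Big|\int\tau_3(x)\,d\xi\Big|.
\end{equation}
Moreover, every bounded measurable function $\varphi\ge0$ on $[0,T]$ satisfies
\begin{equation}\label{eq:dxdt}
\int\varphi\,dt\le2\int\varphi\,dx+CD\sup\varphi.
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from $\dot\eta=(\dot y-\tau_2)-f'(x)(\dot x-\tau_1)$. Next, $\tau\cdot\dot\omega=|c'(x)|\dot x+\tau_2\dot\eta+\tau_3\dot\xi$. Hence
\[
D=T-\int\tau\cdot\dot\omega\,dt=T-L(\g^\e)-\int\tau_2\,d\eta-\int\tau_3\,d\xi,
\]
and \eqref{eq:calib} follows from $T\le L(\g^\e)$. Finally, $\tau_1\ge\frac34$, so the set $\mathcal B=\{\dot x<\frac12\}$ has measure at most $32D$. Since $1\le2\dot x+3\cdot\mathbf 1_{\mathcal B}$, we obtain \eqref{eq:dxdt}.
\end{proof}

\begin{lemma}\label{lem:interp}
We have $\|U\|_\infty\le CI^{1/3}$. If $I\ge D^3$, then also
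\[
\|\eta\|_2^2\le CI^{1/2}D^{1/2},\qquad \|\eta\|_\infty\le CI^{1/8}D^{3/8}.
\]
\end{lemma}

\begin{proof}
The function $U$ is $C$-Lipschitz and $U(0)=0$. Thus $U\ge\frac12\|U\|_\infty$ on an interval of length $\|U\|_\infty/C$, which gives the first bound. Next,
\[
\|\eta\|_\infty^2\le2\|\eta\|_2\|\dot\eta\|_2\le C\|\eta\|_2D^{1/2},\qquad \int\eta^2dx=-2\int x\eta\,d\eta\le CI^{1/2}D^{1/2}.
\]
By \eqref{eq:dxdt}, $\|\eta\|_2^2\le CI^{1/2}D^{1/2}+CD^{3/2}\|\eta\|_2$, so $\|\eta\|_2^2\le CI^{1/2}D^{1/2}+CD^3$. If $I\ge D^3$, the first term dominates, and both remaining bounds follow.
\end{proof}

Put $N=3$ if $q=3/2$, and $N=7/3$ if $q=2$. As in \cite{CLN}, we cut off $\tau$ near the singular point, at a scale that depends on the competitor.

\begin{proposition}\label{prop:gain}
Every competitor satisfies $D\le C|a|D\big(1+(I/D^N)^{1/2}\big)+CI^{1/2}$.
\end{proposition}

\begin{proof}
By \eqref{eq:fg}, the function $\tau_3$ is $C$-Lipschitz, $|\tau_2|\le C|a||x|^{q-1}$, and $|\tau_2'|\le C|a||x|^{q-2}$. An integration by parts gives $|\int\tau_3\,d\xi|\le C\|\xi\|_2\le CI^{1/2}$.

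Let $\delta=D^{1/(2q-1)}\ge D$. Take a smooth function $\chi:\R\to[0,1]$ with $\chi=0$ on $[-\delta,\delta]$, $\chi=1$ outside $[-2\delta,2\delta]$, and $|\chi'|\le2/\delta$. Apply \eqref{eq:dxdt} to functions of $x$, for which the integral in $dx$ is the ordinary integral over $[-\e,\e]$. We get
\[
\int\big((1-\chi)\tau_2\big)^2dt\le Ca^2\delta^{2q-1},\qquad \int\big((\chi\tau_2)'/x\big)^2dt\le Ca^2\delta^{2q-5}.
\]
Therefore
\[
\Big|\int\tau_2\,d\eta\Big|=\Big|\int(1-\chi)\tau_2\,d\eta-\int(\chi\tau_2)'\eta\,dx\Big|\le C|a|\big(\delta^{q-\frac12}D^{1/2}+\delta^{q-\frac52}I^{1/2}\big).
\]
Since $\delta^{q-1/2}=D^{1/2}$ and $\delta^{q-5/2}=D^{1-N/2}$, the claim follows from \eqref{eq:calib}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

It remains to use the last coordinate $v$ of the endpoint.

\begin{proposition}\label{prop:constraint}
Every competitor satisfies $I\le CD^N$.
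\end{proposition}

\begin{proof}
We may assume $I\ge D^3$. Let $\mathcal Q=\alpha_1x^2\eta^2+\alpha_2W^2+\alpha_3\xi^2$, with variable coefficients $\alpha_i\in[\frac12,40]$. By \eqref{eq:dxdt} and Lemma \ref{lem:interp},
\begin{equation}\label{eq:coercive}
I\le4\int\mathcal Q\,dx+CDI^{2/3}.
\end{equation}
We write $\equiv$ for equality along horizontal curves modulo differentials of $C^1$ functions of $(x,y,z,w)$. Such differentials have the same integral on the competitor and on $\g^\e$. Put $k=q+1$ and $R=xy-kw$. Since $xf=k\int_0^xf$, we also have $R=x\eta-kW$. From $2xyw\,dx\equiv-w^2dx$ and $2x\eta W\,dx\equiv-W^2dx$ we get
\begin{equation}\label{eq:hardy}
\big(x^2y^2+k(k+1)w^2\big)dx\equiv R^2dx\equiv\big(x^2\eta^2+k(k+1)W^2\big)dx.
\end{equation}

\noindent\textsc{Case 1: $\M_2$.} Here $k(k+1)=35/4$. The $v$-coordinates of the endpoints agree, so $\int(4x^2\eta^2+35W^2)dx=0$. Then \eqref{eq:coercive} gives $I\le CD^3$.

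\smallskip
\noindent\textsc{Case 2: $\M_3$.} Here $k(k+1)=12$ and $f^2=a^2x^4$. Since $\frac13y^3-f^2y=f\eta^2+\frac13\eta^3-\frac23f^3$, the endpoint condition reads
\[
\int\big((x^2+f)\eta^2+12W^2\big)dx=-\frac13\int\eta^3dx.
\]
As $|f|\le x^2/2$, inequality \eqref{eq:coercive} and Lemma \ref{lem:interp} give $I\le CDI^{2/3}+CI^{5/8}D^{7/8}$. Hence $I\le CD^{7/3}$.

\smallskip
\noindent\textsc{Case 3: $\M_1$.} Put $\zeta=z-x^2$. Along horizontal curves $dB=14R\,dy-28y^2dx$, so
\[
B\,dz\equiv2xB\,dx-\zeta\,dB\equiv(14x^2y^2+35w^2)dx-14\zeta R\,dy+28\zeta y^2dx.
\]
Substituting $z=x^2+\zeta$ in $A$ and using \eqref{eq:hardy}, we obtain
\begin{equation}\label{eq:identity}
A\,dx+B\,dz\equiv4R^2dx-14\zeta R\,dy+9\big[(\kappa-a^2x)\zeta^2+2\zeta(y^2-a^2x^3)\big]dx.
\end{equation}
Write $\zeta=\zeta_*+\xi$, where $\zeta_*(x)=g(x)-x^2$. This function vanishes for $x\ge0$ and equals $\rho x^3/(1-\rho x)$ for $x\le0$. Therefore
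\[
(\kappa-a^2x)\zeta_*=a^2x^3-f^2,\qquad \zeta_*f=\zeta_*f'=0,\qquad |\zeta_*|+|x\zeta_*'|\le C|x|^3.
\]
The square bracket in \eqref{eq:identity} thus equals
\[
(\kappa-a^2x)(\xi^2-\zeta_*^2)+2\zeta_*\eta^2+4f\xi\eta+2\xi\eta^2.
\]
On $\g^\e$ we have $R=\eta=\xi=0$. So the endpoint condition becomes
\begin{multline*}
\int\big(4x^2\eta^2+35W^2+9(\kappa-a^2x)\xi^2\big)dx\\
=-18\int(\zeta_*\eta^2+2f\xi\eta+\xi\eta^2)dx+14\int\zeta_*R\,d\eta+14\int\xi R\,dy.
\end{multline*}
We estimate the right-hand side. First, $|\zeta_*\eta^2|+|f\xi\eta|\le C\e^{1/2}U^2$. Second, integrating by parts,
\[
\int\zeta_*R\,d\eta=\int\Big(-\tfrac12(x\zeta_*)'\eta^2+\tfrac52\zeta_*'W\eta+\tfrac52\zeta_*\eta^2\Big)dx=O(\e I).
\]
Third, $|R|\le CU$ and $|\dot y|\le C\e^{1/2}+|\dot\eta|$. By Lemmas \ref{lem:defect} and \ref{lem:interp},
\[
\int|\xi|\eta^2dt+\int|\xi R\dot y|\,dt\le C\e^{1/2}I+C\|U\|_\infty\big(\|\eta\|_2^2+I^{1/2}\|\dot\eta\|_2\big)\le C\e^{1/2}I+CI^{5/6}D^{1/2}.
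\]
Now \eqref{eq:coercive} yields $I\le C\e^{1/2}I+CI^{5/6}D^{1/2}+CI^{2/3}D$. For small $\e$ this gives $I\le CD^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:models}]
If a competitor exists, Propositions \ref{prop:gain} and \ref{prop:constraint} give $D\le C|a|D+CD^{7/6}$. Since $0<D\le6\e$, this is impossible for small $|a|$ and $\e$.
\end{proof}

Parametrize $\g^\e$ by arc-length, with $x=0$ at time $0$. Its control $\tau(x(t))$ is $\frac12$-H\"older in $\M_1$ and $\M_2$, and Lipschitz in $\M_3$. Moreover, $x(t)=t+o(t)$ and $y(t)=f(t)+o(|t|^q)$. So the curves in $\M_1$ and $\M_2$ have no first-order expansion at $0$ with remainder $o(|t|^{3/2})$. The curve with $f=ax|x|$ in $\M_3$ has no second-order expansion at $0$. The lifts given by Lemma \ref{lem:lift} have the same properties, because they have the same control and project smoothly onto these curves.

\begin{proof}[Proof of Theorem \ref{thm:carnot}(ii)]
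Either $r\ge3$ and $s\ge4$, or $s\ge5$. In the first case, fix $\rho=a_0^2/2$. For $a\in[a_0/\sqrt2,a_0]$, consider the model $\M_1$ with $\kappa=a^2/\rho$. By Theorem \ref{thm:models} and Lemmas \ref{lem:lift} and \ref{lem:algebras}, the control of $\g^\e$ defines a geodesic $\g_a$ of $\F_{r,s}$ that passes through the identity at time $0$. The model depends on $a$, but the group does not, and neither does $c|_{[-\e,0]}$. Hence the curves $\g_a$ coincide for $t\le0$. For $t>0$ they are pairwise different, since $y=ax^{3/2}$. In the second case we argue in the same way with $\M_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:manifold}(ii)]
By Theorem \ref{thm:carnot}(ii), only the types $(r,3)$ with $r\ge3$ and $(2,4)$ remain. For $(r,3)$, note that the parameters $\pm a$ define the same model $\M_1$. Lift the two corresponding curves to $G_1\times\R^{r-3}$. For $(2,4)$, lift to $G_3$ the two curves of $\M_3$, which agree exactly for $x\le0$. These groups have the required types by Lemma \ref{lem:algebras}.
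\end{proof}

\section{Obstructions to optimality}\label{sec:cut}

We return to the notation of Section \ref{sec:prelim}, for a geodesic $\g:[-T_0,T_0]\to M$. We extend the frame to compactly supported fields. From now on, constants may depend on $\g$, and $T>0$ is small. \emph{Throughout this section we assume that $U_3=T_oM$.} Define
\[
K=\big\{\nu\in\R^r:\ h_{[X_\nu,[X_i,X_j]]}(0)=0\text{ for all }i,j\text{ and all }\la\in\Lambda\big\}.
\]
For $\la\in\Lambda$, differentiating $h_{[X_i,X_j]}=0$ gives $h_{[X_u,[X_i,X_j]]}=0$. Since the functions $h_E$ are Lipschitz,
\begin{equation}\label{eq:nearK}
\dist(u(t),K)\le C|t|\qquad\text{for a.e. }t.
\end{equation}

Fix a unit vector $\nu\in K$ and a finite-dimensional space $\mathcal P$ of bounded functions on $[-T,T]$ that contains the constants. Let $\Pi$ be the $L^2$-orthogonal projection onto $\mathcal P$, and define $\phi$ by
\[
\dot\phi=\Pi(u\cdot\nu)-u\cdot\nu,\qquad\phi(-T)=0.
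\]
Then $\phi(T)=0$ and
\begin{equation}\label{eq:m}
m:=\max|\phi|\le\sqrt{2T}\,\|\dot\phi\|_2\le2T.
\end{equation}
We replace $u$ by $u+\dot\phi\,\nu$ on $[-T,T]$. This saves at least $\frac12\|\dot\phi\|_2^2$ in length, because
\[
\int_{-T}^T|u+\dot\phi\,\nu|\,dt\le\frac12\int_{-T}^T\big(1+|u+\dot\phi\,\nu|^2\big)dt=2T-\frac12\|\dot\phi\|_2^2.
\]
To follow the endpoint we use Goh's change of variables, cf.\ \cite{AS}. The trajectories of the new control are the curves $e^{\phi(t)X_\nu}P_t(k(t))$, where $\dot k=\beta_t(k)$ and
\begin{equation}\label{eq:beta}
\beta_t=\big((e^{\phi X_\nu})^*X_u-X_u\big)^t=\sum_{j=1}^3\frac{\phi^j}{j!}\big(\operatorname{ad}_{X_\nu}^jX_u\big)^t+O(m^4).
\end{equation}
Estimates on vector fields are meant in the $C^2$ norm of a fixed chart centered at $o$. Let $\Theta$ be the flow of $\beta_t$ from $-T$ to $T$, and put $b=\Theta(o)$. Then $\|\Theta-\mathrm{id}\|_{C^2}\le CTm$ and
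\begin{equation}\label{eq:b}
b=\int_{-T}^T\beta_t(o)\,dt+O(T^2m^2).
\end{equation}

The next lemma is a form of the cut-and-correct method of \cite{LM,HL,MPV}. The graded correction is the one of \cite[Lemmas 2.14 and 2.15]{LL}.

\begin{lemma}\label{lem:correct}
We have $\|\dot\phi\|_2^2\le C\big(|b|+\dist(b,U_1)^{1/2}+\dist(b,U_2)^{1/3}+(Tm|b|)^{1/3}\big)$.
\end{lemma}

\begin{proof}
Choose brackets $E_j$ of lengths $d_j\le3$ and times $t_j$ such that the vectors $E_j^{t_j}(o)$ form a basis of $T_oM$, and those with $d_j\le k$ span $U_k$ for each $k\le3$. By continuity, the times can be taken distinct and nonzero. These data do not depend on $T$, so we may assume $T<\min|t_j|$. Use this basis for linear coordinates in the chart.

Follow the modified control, and insert a jump $e^{\sigma_jE_j}$ at each time $t_j$. The endpoint, transported back by $P_{T_0}^{-1}$, is
\[
\Phi(\sigma)=\Phi^+_\sigma\circ\Theta\circ\Phi^-_\sigma(o),
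\]
where $\Phi_\sigma^\pm$ is the composition of the flows $e^{\sigma_jE_j^{t_j}}$ with $\pm t_j>0$. We have $\Phi(0)=b$ and $D\Phi(0)=\mathrm{Id}+O(Tm)$, and $D^2\Phi$ is uniformly bounded. Since $|b|\le CTm$, the inverse function theorem gives $\sigma=-b+O(Tm|b|)$ with $\Phi(\sigma)=o$.

By (F3), each jump can be replaced by a horizontal path of length at most $C|\sigma_j|^{1/d_j}$. The resulting curve has the same endpoints as $\g$, so $\frac12\|\dot\phi\|_2^2\le C\sum_j|\sigma_j|^{1/d_j}$. Finally, $|b_j|\le C\dist(b,U_{d_j-1})$ when $d_j\ge2$.
\end{proof}

\begin{proposition}\label{prop:cut}
The following estimates hold.
\begin{enumerate}[(i)]
\item We have $\|\dot\phi\|_2^2\le C(Tm)^{2/3}$, and hence $\|\dot\phi\|_2^2\le CT^{3/2}$.
\item Let $r\le3$, $K=\vspan\{e_1,e_2\}$ and $E=[X_1,X_2]$. Assume that the numbers
\[
H_{ji}:=h_{[X_j,[X_i,E]]}(0),\qquad i,j\in\{1,2\},
\]
vanish for all $\la\in\Lambda$. If $\nu=e_2$ and $\mathcal P=\vspan\{1,x_1\}$, then $\|\dot\phi\|_2\le CT$.
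\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:adjoint}, the first-order term of \eqref{eq:beta} contributes
\[
\int\phi\,[X_\nu,X_u]^t(o)\,dt=\int\dot\phi\,X_\nu^t(o)\,dt\in U_1.
\]
Thus $\dist(b,U_1)\le CTm^2$ by \eqref{eq:b}.

Proof of (i). Since $\nu\in K$, we have $h_{[X_\nu,[X_\nu,X_u]]}=O(T)$ for $\la\in\Lambda$. Hence \eqref{eq:m}--\eqref{eq:b} give $\dist(b,U_2)\le CT^2m^2$. Lemma \ref{lem:correct}, with $|b|\le CTm$ and $m\le2T$, yields the first bound. The second one follows from \eqref{eq:m}.

Proof of (ii). By \eqref{eq:nearK}, $u_3=O(T)$ if $r=3$. Therefore $\beta_t=-\phi u_1E+O(Tm)$. Let $F(t)=\int_{-T}^t\phi u_1$. Then $F(T)=-\int\dot\phi\,x_1\,dt=0$ by the choice of $\mathcal P$. The solution with $k(-T)=o$ satisfies $k(t)=-F(t)E(o)+O(T^2m)$. It follows that $|b|\le CT^2m$, and that
\[
b-\int\beta_t(o)\,dt=\int D\beta_t(o)k(t)\,dt+O(T^3m^3)=\Big(\int F\dot F\,dt\Big)DE(o)E(o)+O(T^3m^2).
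\]
The last integral is zero, so the remainder in \eqref{eq:b} improves to $O(T^3m^2)$.

Let $\la\in\Lambda$. The functions $h_{[X_j,[X_2,E]]}$, $j=1,2$, vanish at $0$, and $u_3=O(T)$. So \eqref{eq:adjoint} gives $h_{[X_2,E]}=O(T^2)$. Also $h_{[X_2,[X_2,X_3]]}=O(T)$, because $e_2\in K$. Consequently
\[
h_{\operatorname{ad}^2_{X_2}X_u}=O(T^2),\qquad h_{\operatorname{ad}^3_{X_2}X_u}=O(T).
\]
By \eqref{eq:beta} and $m\le2T$, we conclude that $\dist(b,U_2)\le CT^3m^2$. Now Lemma \ref{lem:correct} and \eqref{eq:m} give
\[
\|\dot\phi\|_2^2\le C\big(T^{1/2}m+Tm^{2/3}\big)\le C\big(T\|\dot\phi\|_2+T^{4/3}\|\dot\phi\|_2^{2/3}\big),
\]
which proves the claim.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

The optimality statements follow from the lifts to $\F_{3,4}$, $\F_{2,5}$, $G_1$ and $G_3$ constructed in Section \ref{sec:proof}. We prove the expansion at $t_0=0$. In a chart we have $\g(t)=o+X_{\bx(t)}(o)+O(t^2)$. So it suffices to find a unit vector $u_0$ with
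\begin{equation}\label{eq:goal}
\bx(t)=tu_0+O(|t|^q).
\end{equation}
We may assume that $\g$ is not normal, so that $\Lambda\ne0$. We will often use the following consequence of Theorem \ref{thm:carnot}(i). In a Carnot group of type $(3,4)$, if $\bx$ lies in a plane on a closed interval, then $\g$ is analytic on that interval. Indeed, it is then a geodesic in a coset of a Carnot subgroup of rank two.

\subsection{Reduction to $U_3=T_oM$}
Suppose that some $\la\neq0$ annihilates $U_3$. We show that $\g$ is smooth near $0$. This situation cannot occur in step three. In a Carnot group of type $(3,4)$, we get $\la([\bx(t),V_3])=0$ with $\la|_{V_4}\ne0$, so $\bx$ is planar.

In rank two, put $E=[X_1,X_2]$ and $H(t)=(h_{[X_j,[X_i,E]]}(t))_{j,i}$. This matrix is symmetric, and $H(t)u(t)=0$ by \eqref{eq:adjoint}. In step four we have $H(0)\neq0$, and Lemma \ref{lem:line} applies.

In a Carnot group of type $(2,5)$, the matrix $H$ is a nonzero affine function of $\bx$, and its determinant vanishes along the curve. If this determinant is a nonzero polynomial, Lemma \ref{lem:conic} applies. Otherwise $H=\ell(\bx)\,\mu\otimes\mu$ for an affine function $\ell\neq0$ and a linear form $\mu\ne0$, and $\ell(\bx)\mu(\dot\bx)=0$. On each interval where $\ell(\bx)\neq0$, the curve $\bx$ runs monotonically along a line $\{\mu=\mathrm{const}\}$. Hence $\ell(\bx)$ cannot vanish at both ends of such an interval. It follows that, on each side of $0$ and close to it, either $\ell(\bx)\equiv0$ or $\mu(\bx)\equiv0$. Lemma \ref{lem:conic} applies again, to the polynomial $\ell\mu$.

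From now on we assume $U_3=T_oM$.

\subsection{The tangent direction}
Let $\bar u_T$ be the mean of $u$ on $[-T,T]$. Apply Proposition \ref{prop:cut}(i), with $\mathcal P$ the constants, to an orthonormal basis of $K$. Together with \eqref{eq:nearK}, this gives $\int_{-T}^T|u-\bar u_T|^2\le CT^{3/2}$. Thus $|\bar u_T-\bar u_{T'}|\le CT^{1/4}$ for $T/2\le T'\le T$. So $\bar u_T$ converges, with rate $T^{1/4}$, to a unit vector $u_0\in K$.

Rotate the frame by a constant matrix so that $u_0=e_1$ and $K=\vspan\{e_1,\dots,e_{\dim K}\}$. Since $1-u_1=\frac12|u-e_1|^2$, we obtain
\begin{equation}\label{eq:tangent}
\mathcal E(T):=\int_{-T}^T|u-e_1|^2dt\le CT^{3/2},\qquad |x_1(t)-t|\le\tfrac12\mathcal E(|t|),\qquad x_j(t)=o(t)\ \text{ for }j\ge2.
\end{equation}
Moreover, $x_j=O(t^2)$ for $j>\dim K$, by \eqref{eq:nearK}. So \eqref{eq:goal} holds with $q=3/2$ if $\dim K=1$. If in addition $r=2$, then $\g$ is smooth near $0$ by Lemma \ref{lem:line}, applied with $E_i=[X_i,[X_1,X_2]]$.

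\subsection{The case $\dim K=2$}
Let $E=[X_1,X_2]$ and $\la\in\Lambda$. We have $h_{[X_i,E]}(0)=0$ for $i=1,2$, by the definition of $K$. If $r=3$, the same holds for $i=3$ by the Jacobi identity. Also $H_{12}=H_{21}$. Integrating \eqref{eq:adjoint} twice and using $u_3=O(t)$, we get
\begin{equation}\label{eq:quadratic}
0=2h_E(t)=H_{11}x_1^2+2H_{12}x_1x_2+H_{22}x_2^2+O(|t|^3).
\end{equation}
By \eqref{eq:tangent}, $H_{11}=0$. If $H_{12}\ne0$, then $x_2=O(t^2)$. If $H_{12}=0\ne H_{22}$, then $x_2=O(|t|^{3/2})$.

Suppose now that $H=0$ for every $\la\in\Lambda$. By Proposition \ref{prop:cut}(ii), there are numbers $\alpha_T,\alpha'_T$ with
\[
\|u_2-\alpha_T-\alpha'_Tx_1\|_{L^2(-T,T)}\le CT.
\]
Since $x_1=t+o(t)$, the norm of $\alpha+\alpha'x_1$ in $L^2(-T,T)$ is comparable to $T^{1/2}(|\alpha|+T|\alpha'|)$. Comparing two consecutive scales gives
\[
|\alpha_T-\alpha_{T/2}|+T|\alpha'_T-\alpha'_{T/2}|\le CT^{1/2}.
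\]
Furthermore $\alpha_T\to0$, by \eqref{eq:tangent}. Summing over dyadic scales, we find $|\alpha'_T|\le CT^{-1/2}$ and $|\alpha_T|\le CT^{1/2}$. Thus $\|u_2\|_{L^2(-T,T)}\le CT$, and again $x_2=O(|t|^{3/2})$. This proves \eqref{eq:goal} with $q=3/2$ whenever $\dim K=2$.

We now improve the exponent in type $(2,4)$, where $H\neq0$ for every nonzero $\la\in\Lambda$. We claim that $x_2=O(t^2)$. Only the case $H_{12}=0\neq H_{22}$ needs a proof. Let $m_2(t)=\max_{[-|t|,|t|]}|x_2|$. Every triple iterated integral of $u$ in which $u_2$ appears is $O(t^2m_2)$, by integration by parts. One more term of the expansion \eqref{eq:quadratic} therefore gives
\[
x_2^2=c_0x_1^3+O(t^2m_2+t^4)
\]
for some constant $c_0$. The error is $o(|t|^3)$ and $x_1$ takes both signs, so $c_0=0$. Hence $m_2^2\le C(t^2m_2+t^4)$, which proves the claim.

It follows that $|\bx(t)-te_1|\le C\mathcal F$ on $[-T,T]$, where $\mathcal F=T^2+\mathcal E(T)=o(T)$. Apply Proposition \ref{prop:cut}(i) to $\nu=e_1,e_2$, with $\mathcal P$ the constants. Then $m\le C\mathcal F$, and
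\[
\mathcal E(T)=\int_{-T}^T|u-\bar u_T|^2dt+2T|\bar u_T-e_1|^2\le C(T\mathcal F)^{2/3}+C\mathcal F^2/T.
\]
The last term is $o(\mathcal F)$, so $\mathcal F\le CT^2$. This is \eqref{eq:goal} with $q=2$, and part (ii) is proved.

\subsection{The case $\dim K=3$}
Now every Goh covector annihilates the brackets of length three at $o$. As $\Lambda\neq0$, this happens only when $M$ is a Carnot group of type $(3,4)$. Identify $V_1$ with $\R^3$, take $\la$ as in (F1), and set
\[
S(a,b,c,d)=\la([a,[b,[c,d]]]),\qquad a,b,c,d\in V_1.
\]
Then $S\ne0$ and $h_{[b,[c,d]]}(t)=S(\bx(t),b,c,d)$. The form $S$ is skew in $c,d$, its cyclic sum in $b,c,d$ is zero, and
\begin{equation}\label{eq:swap}
S(a,b,c,d)-S(b,a,c,d)=\la([[a,b],[c,d]]).
\end{equation}
The Goh and Legendre conditions say that, almost everywhere,
\begin{equation}\label{eq:GL}
S(\bx,u,\cdot,\cdot)=0,\qquad L_t:=S(\bx,\cdot,u,\cdot)\ge0.
\end{equation}
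Here $L_t$ is symmetric, by the first identity and the cyclic relation.

Divide \eqref{eq:GL} by $t$, average over $[0,T]$ and over $[-T,0]$, and let $T\to0$. By \eqref{eq:tangent}, we get $S(e_1,e_1,\cdot,\cdot)=0$, and the symmetric form $S(e_1,\cdot,e_1,\cdot)$ is both nonnegative and nonpositive. Hence it is zero.

Write $\bx=x_1e_1+\by$, with $\by$ in the plane $\Sigma=\vspan\{e_2,e_3\}$. We must show that $\by=O(|t|^{3/2})$. Below, $a,b,c,d$ belong to $\Sigma$. By \eqref{eq:swap}, $S(a,e_1,e_1,b)=\mu\det(a,b)$ for a constant $\mu$. So \eqref{eq:GL} gives
\[
\mu\,u_1\det(\by,b)+S(\by,\dot\by,e_1,b)=0.
\]
Suppose that $\mu\ne0$. Then $|u_1|\le C|\dot\by|$ where $\by\neq0$, so $|\dot\by|$ is bounded below there. Also $\dot\by=0$ a.e.\ on $\{\by=0\}$. Hence $|\dot\by|\le C|\dot\by|^2$ a.e., and $|\by(t)|\le C\mathcal E(|t|)\le C|t|^{3/2}$, as required.

Assume then that $\mu=0$, so that $S$ vanishes whenever two of its arguments are $e_1$. Define
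\begin{align*}
\psi(a)&=S(a,e_1,e_2,e_3),& \chi(a)&=S(e_1,a,e_2,e_3),\\
\mathcal N(a,b,d)&=S(a,b,e_1,d),& Q(a,b)&=S(a,b,e_2,e_3).
\end{align*}
Since $L_t\ge0$ and $L_t(e_1,e_1)=0$, we have $L_t(e_1,\cdot)=0$. This means $\psi(\by)\dot\by=0$, and so $\psi(\by)\equiv0$. If $\psi\ne0$, the curve $\bx$ is planar and we are done.

Let $\psi=0$. By the cyclic relation and \eqref{eq:swap}, the form $\mathcal N$ is symmetric in $b,d$, the form $Q$ is symmetric, and
\begin{equation}\label{eq:N}
\mathcal N(a,b,d)-\mathcal N(b,a,d)=-\chi(d)\det(a,b).
\end{equation}
The Goh condition in \eqref{eq:GL} becomes
\begin{equation}\label{eq:goh2}
\mathcal N(\by,\dot\by,\cdot)=0,\qquad x_1\chi(\dot\by)+Q(\by,\dot\by)=0.
\end{equation}

\noindent\textsc{Case 1: $\chi\ne0$.} Let $d_0$ span $\ker\chi$. The form $\mathcal N(\cdot,\cdot,d_0)$ is symmetric by \eqref{eq:N}, so $\mathcal N(\by,\by,d_0)\equiv0$. If this form is nonzero, then $\by$ lies in a union of at most two lines. If it is zero, then $\mathcal N(a,b,d)=\ell(a)\chi(b)\chi(d)$ for a linear form $\ell$. In that case $\ell\neq0$ by \eqref{eq:N}, and $\ell(\by)\chi(\dot\by)=0$ by \eqref{eq:goh2}.

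In both situations, at almost every time with $\chi(\dot\by)\ne0$, the point $\by$ lies on one of at most two fixed lines. At almost every such time $\dot\by$ lies on the same line, and so $|\dot\by|\le C|\chi(\dot\by)|$. The second equation in \eqref{eq:goh2} then gives $|x_1|\le C|\by|$, which fails for small $t\ne0$. Thus $\chi(\by)\equiv0$ near $0$, and $\bx$ is planar there.

\smallskip
\noindent\textsc{Case 2: $\chi=0$ and $\mathcal N\ne0$.} Now $\mathcal N$ is fully symmetric, and \eqref{eq:goh2} integrates to $\mathcal N(\by,\by,\cdot)=0$. A nonzero binary cubic has at most one multiple root. Hence $\by$ stays on a line, and $\bx$ is planar.

\smallskip
\noindent\textsc{Case 3: $\chi=0$ and $\mathcal N=0$.} Then $S$ vanishes whenever one argument is $e_1$. Hence $Q\ne0$, and $Q(\by,\by)\equiv0$ by \eqref{eq:goh2}. If $Q$ is semidefinite, $\bx$ is planar. Otherwise, in a suitable basis of $\Sigma$, the form $S(a,b,c,d)$ is a positive multiple of
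\[
(a_2b_3+a_3b_2)(c_2d_3-c_3d_2).
\]
Testing $L_t\ge0$ on the two basis vectors gives $y_2\dot y_2\ge0$ and $y_3\dot y_3\le0$. Therefore $y_2=0$ for $t\le0$, and $y_3=0$ for $t\ge0$. Each half of $\bx$ is planar, hence analytic up to $t=0$, and \eqref{eq:tangent} gives $\by=O(t^2)$.

\smallskip
In every case \eqref{eq:goal} holds, and Theorem \ref{thm:sharp} is proved. \qed

\end{document}
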